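\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\CA{{\mathcal A}}
\def\CD{{\mathcal D}}
\def\CF{{\mathcal F}}
\def\CO{{\mathcal O}}
\def\CT{{\mathcal T}}
\def\SG{{\mathscr G}}
\def\SH{{\mathscr H}}
\def\SU{{\mathscr U}}
\def\SX{{\mathscr X}}
\def\bb{{\mathbf b}}
\def\fm{{\mathfrak m}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\qt}{qt}
\DeclareMathOperator{\dist}{dist}

\title{Generic resonances for arbitrary trapped sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a generic semiclassical Hamiltonian on $\R^n$, we prove that every ergodic measure on the trapped set produces resonances at distance $\CO(h)$ from the real axis, with bounds on their number and depth given by its entropy and Lyapunov exponents. No hyperbolicity and no periodic orbit are needed. Generically, trapping is therefore equivalent to the presence of resonances in a strip, and the exponent in the fractal Weyl upper bound is optimal in every dimension.
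\end{abstract}

\maketitle

\section{Introduction} \label{s1}

This paper deals with the self-adjoint operators on $L^2(\R^n)$, $n=d+1\geq2$, given by
\begin{equation} \label{a1}
P=P(v)=-h^2\Delta+\chi\Op(v)\chi .
\end{equation}
Here $\Op$ is the semiclassical Weyl quantization, $\chi\in C_0^\infty(\R^n;[0,1])$ is fixed, and $\{\chi>0\}$ is an open ball centered at $0$. The symbol $v$ belongs to the Fr\'echet space $\SX$ of real functions, independent of $h$, such that $\partial_x^\alpha\partial_\xi^{\alpha'}v=\CO(\langle\xi\rangle^{-|\alpha'|})$ for all $\alpha,\alpha'$. This class contains the Schr\"odinger operators with smooth potential compactly supported in the ball, and is contained in the class of Sj\"ostrand and Zworski \cite{SZ07}. The resonances of $P$ are the poles of the continuation of its truncated resolvent (see \cite{DZ}). We fix $E_0>0$ and count them with multiplicity:
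\begin{equation*}
N(P;\varepsilon,\gamma)=\#\big\{z\text{ resonance of }P;\ |\re z-E_0|<\varepsilon,\ \im z>-\gamma h\big\},\qquad 0<\varepsilon<E_0/2 .
\end{equation*}
Let $p=\xi^2+\chi^2v$ and $\varphi_t=\exp(tH_p)$. The trapped set $K$ is the union of the bounded trajectories in $p^{-1}(E_0)$. It is compact, and it lies over $\{\chi>0\}$ since $H_p^2|x|^2=8E_0$ elsewhere on $p^{-1}(E_0)$.

Two conjectures describe how $K$ should produce resonances. The modified Lax--Phillips conjecture, stated by Ikawa \cite{Ik} for obstacles, predicts that any trapping creates resonances in some strip, here of width $\CO(h)$. The fractal Weyl conjecture (see \cite{LSZ} and \cite[Section 6]{No}) predicts that the upper bounds of \cite{Sj90,SZ07} for hyperbolic trapped sets are optimal. In both cases one has to exclude destructive interference between trajectories. Such interference does occur: Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ} have given an operator whose homoclinic trajectories cancel each other and push the resonances away from the real axis. In their example, a small real perturbation brings the resonances back. We show that, at a regular energy, the resonances predicted by the dynamics can always be recovered by a small perturbation, whatever the trapped set.

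Assume that $E_0$ is a regular value of $p$, and let $\mu$ be an ergodic invariant probability measure on $K$. Its Lyapunov exponents on the transversal bundle $T(p^{-1}(E_0))/\R H_p$ are $\pm\lambda_j$, with $0\leq\lambda_1\leq\cdots\leq\lambda_d$. Its entropy satisfies Ruelle's inequality $H\leq\lambda_1+\cdots+\lambda_d$. We set
\begin{equation} \label{a2}
D(\mu)=\inf_{\tau\geq0}\Big(H\tau+\sum_{j=1}^d(1-\lambda_j\tau)_+\Big),\qquad\Gamma(\mu)=\frac12\Big(\sum_{j=1}^d\lambda_j-H\Big).
\end{equation}
The first number is a dimension of Kaplan--Yorke type \cite{KY}. It equals $d$ if $\Gamma(\mu)=0$. Otherwise $D(\mu)=q+(H-\lambda_1-\cdots-\lambda_q)/\lambda_{q+1}$, where $q$ is the largest integer with $\lambda_1+\cdots+\lambda_q\leq H$. The main result reads as follows.

\begin{theorem}[Resonances generated by a measure]\sl \label{t1}
There is a dense $G_\delta$ set $\SG\subset\SX$ such that the following holds for $v\in\SG$. The energy $E_0$ is a regular value of $p$ and, for every ergodic measure $\mu$ on $K$ and all $\nu<D(\mu)$, $\gamma>\Gamma(\mu)$ and $\varepsilon>0$ small,
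\begin{equation*}
\limsup_{h\to0}h^{1+\nu}N(P;\varepsilon,\gamma)=+\infty\qquad\text{and}\qquad\limsup_{h\to0}h^{\nu}N(P;\varepsilon h,\gamma)=+\infty .
\end{equation*}
\end{theorem}

When $D(\mu)=0$, the second relation says that $N(P;\varepsilon h,\gamma)\geq1$ along a sequence $h\to0$. A non-empty trapped set always carries an ergodic measure. Conversely, if $K=\emptyset$, there is no resonance within $h|\ln h|$ of $E_0$ for $h$ small \cite[Theorem 1]{SZ07}. As in \cite{BFRZ}, let the quantum trapping $\qt(P)$ be the upper limit, as $h\to0$, of the supremum of $h/|\im z|$ over the resonances near $E_0$ with $|\re z-E_0|\leq Ch$. We then obtain the generic, semiclassical form of Ikawa's conjecture.

\begin{theorem}[Classical and quantum trapping]\sl \label{t2}
For $v\in\SG$, we have $\qt(P)>0$ if and only if $K\neq\emptyset$. In that case, $\qt(P)\geq\sup_\mu\Gamma(\mu)^{-1}$.
\end{theorem}

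Suppose now that $K$ is a hyperbolic set, with upper Minkowski dimension $2\nu_0+1$. By \cite[Theorem 3]{SZ07},
\begin{equation} \label{a3}
N(P;Ch,\gamma)=\CO(h^{-\nu})\qquad\text{for all }\nu>\nu_0\text{ and }C,\gamma>0 .
\end{equation}
Generically, this exponent cannot be improved.

\begin{theorem}[Fractal Weyl law]\sl \label{t3}
Let $v\in\SG$ be such that $K$ is non-empty and hyperbolic. For all $C>0$ and $\gamma>\sup_\mu\Gamma(\mu)$,
\begin{equation*}
\limsup_{h\to0}\frac{\ln N(P;Ch,\gamma)}{|\ln h|}=\nu_0=\sup_\mu D(\mu).
\end{equation*}
\end{theorem}

No conformality, pinching or transitivity is assumed. For hyperbolic $K$, the variational principle shows that $\inf_\mu\Gamma(\mu)$ is half the classical escape rate. Theorem \ref{t2} thus bounds the generic spectral gap by this number, which is the value conjectured by Jakobson and Naud \cite{JN} for hyperbolic surfaces. At the other extreme, a measure whose exponents all vanish has $\Gamma(\mu)=0$ and $D(\mu)=n-1$. This matches the general upper bound $\CO(h^{1-n})$ of \cite[Theorem 2]{SZ07}.

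These statements come from an instability result which needs no genericity.

\begin{theorem}[Creation of resonances]\sl \label{t4}
Let $v\in\SX$ be such that $E_0$ is a regular value of $p$. Let $\mu$ be an ergodic measure on $K$, $\nu<D(\mu)$, $\gamma>\Gamma(\mu)$, $0<\varepsilon<E_0/2$, and let $\SU$ be a neighborhood of $0$ in the real Schwartz space on $T^*\R^n$. There exist a set $\SH\subset\,]0,1]$ with $0\in\overline\SH$ and symbols $w_h\in\SU$ such that
\begin{equation*}
N\big(P(v+w_h);\varepsilon,\gamma\big)\geq h^{-1-\nu}\qquad\text{for }h\in\SH .
\end{equation*}
If $\mu$ has positive entropy, $\SH$ contains all small $h$.
\end{theorem}

Two limitations should be kept in mind. For a fixed operator, we obtain the exponent along a sequence of values of $h$, and not an asymptotic formula. Moreover, the perturbations are microlocal. We do not prove the corresponding statements for generic potentials or obstacles.

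Sharp lower bounds in strips were known when the resonances can be constructed: for a hyperbolic closed orbit \cite{GS}, from quasimodes \cite{TZ}, for pinched normally hyperbolic sets \cite{Dy}, and for a solvable model of open quantum map \cite{NZ}. For fractal trapped sets, trace formulas give sublinear bounds, see Guillop\'e and Zworski \cite{GZ} and Schenck \cite{Sc}. These correspond to $\nu<0$ above and rely on periodic orbits. Much more is known about upper bounds: see \cite{NSZ,Va,Cu1,So} for hyperbolic sets, and Dyatlov and Galkowski \cite{DG} for general trapping. Lower bounds on the resolvent for general trapping are proved in \cite{BBR,DW}, but they do not yield resonances. Generic or random potentials have been used by Christiansen \cite{Ch}, Sj\"ostrand \cite{Sj14} and Cunningham \cite{Cu2} to count resonances in larger regions, with bounds which do not involve the trapped set.

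Our proof uses no trace formula. We study the singular values of the propagator at a time $T_0|\ln h|$, with $T_0$ arbitrarily large. An absorbing term keeps only trajectories which are typical for $\mu$, and small random translations, similar to those of Jordan, Pollicott and Simon \cite{JPS}, remove the interference between them. The fourth moment of the singular values is a sum over domain walls, as for random tensor networks \cite{Ha}, and the cheapest wall gives the infimum in \eqref{a2}. A subharmonicity argument in the spirit of Herman \cite{He} replaces the absorbing term by a self-adjoint one. Finally, the fractional moment method of Aizenman and Molchanov \cite{AM} provides a resonance expansion, which turns singular values into resonances.

Section \ref{s2} contains the construction of the perturbation, and Section \ref{s3} the proof of Theorem \ref{t4}. Theorems \ref{t1} and \ref{t3} are deduced in Section \ref{s4}.

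\section{Construction of the perturbation} \label{s2}

We fix the data of Theorem \ref{t4} and write $D=D(\mu)$, $\Gamma=\Gamma(\mu)$, $\lambda=\sum_j\lambda_j$ and $L=|\ln h|$. On $\R^{2d}$, we set $\Lambda^\tau(y,\eta)=(e^{\lambda_j\tau}y_j,e^{-\lambda_j\tau}\eta_j)_j$. Let $k$ be such that $\SU$ contains a ball for a seminorm involving at most $k$ derivatives. Three constants are chosen in the following order:
\begin{itemize}
\item $\delta>0$ is small, depending on $\mu$, $D-\nu$ and $\gamma-\Gamma$;
\item $\beta>0$ is small, depending also on $\delta$ and $k$;
\item $T_0$ is large, and is fixed at the end of Section \ref{s3}.
\end{itemize}
The constants $c,C>0$ may depend on them, but never on $h$. A quantity is \emph{tame} if it is bounded by $h^{-o(1)}$. The sign $\equiv$ means equality modulo $\CO(h^\infty)$. For operators microlocalized in a compact set, this holds in all the Schatten norms $\|\cdot\|_j$. The class $S_\beta$ consists of the symbols with $\partial^\alpha a=\CO(h^{-\beta|\alpha|})$, and we refer to \cite{Zw} for its calculus.

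Let $\ell$ be a fixed small multiple of $L$, such that the derivatives of order $j\geq1$ of $\varphi_\tau$ are $\CO(h^{-j\beta/4})$ for $|\tau|\leq3\ell$ near the energy surface. For these times, Egorov's theorem holds and sends $S_{2\beta}$ into $S_{3\beta}$.

Near each point of $K$, there are canonical coordinates $(t,e,\zeta)$, with $\zeta=(y,\eta)\in\R^{2d}$, centered at that point and such that $p=E_0+e$. There is also a microlocally unitary Fourier integral operator $F$ with $(P-E_0)F\equiv FhD_t$ in this chart (see \cite{SZ02} and \cite[Theorem 12.3]{Zw}). We only use translates in $(t,\zeta)$ of finitely many such charts. Suppose that $\varphi_\tau$, $\tau\leq2$, sends the center of a chart close to the center of another one. Then $F'^*e^{-i\tau(P-E_0)/h}F$ commutes microlocally with $hD_t$, so that
\begin{equation} \label{b1}
F'^*e^{-i\tau(P-E_0)/h}F\equiv M(hD_t)
\end{equation}
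near the center. Here $M(e)$ is a microlocally unitary Fourier integral operator on $L^2(\R^d)$, which quantizes the Poincar\'e map at energy $E_0+e$. Up to constant phases, these operators form a bounded family. We call such a transition a \emph{step} of duration $\tau$.

\begin{lemma}\sl \label{l1}
There exist a set $\SH$ as in Theorem \ref{t4}, a chart with section $\Sigma=\{t=e=0\}$, and $0<a<a'<\beta/4$ with the following property. Set $r=h^a$ and $\sigma=h^{a'}$. For $h\in\SH$, there are points $\rho_0,\ldots,\rho_m\in\Sigma\cap K$ near the center of the chart, times $\ell_1,\ldots,\ell_m\in[c,2\ell]$ with
\begin{equation*}
T_0L\leq T:=\ell_1+\cdots+\ell_m\leq CL,
\end{equation*}
and finite sets $\CA_1,\ldots,\CA_m$ of orbit segments in $K$, called letters, such that:

$i)$ A letter of $\CA_j$ goes from $\Sigma\cap\overline B(\rho_{j-1},\sigma)$ to $\Sigma\cap\overline B(\rho_j,\sigma)$ in time $\ell_j+\CO(\sigma)$. In between, it meets none of the discs $\Sigma\cap B(\rho_i,r)$.

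$ii)$ We have $\#\CA_j\geq e^{(1-\delta)H\ell_j}$, and $\#\CA_j=1$ if $H=0$. Two distinct letters of $\CA_j$ are at distance at least $c$ at some time.

$iii)$ Either $m$ is bounded and the discs are disjoint, or $H=0$ and $\rho_j,\ell_j,\CA_j$ are independent of $j$.

$iv)$ Consider a word in $\CA_1\times\cdots\times\CA_m$. Cut its $j$-th letter into steps with durations $\tau_i\in[c,2]$ and sum $\ell_j$. Use charts centered on the letters, except at the junctions, where the chart of $\Sigma$ is translated to $\rho_j$. Then the Poincar\'e maps $\kappa_i$ at energy $E_0$ satisfy
\begin{equation*}
\kappa_i(0)=\CO(\sigma),\qquad S_{i+1}^{-1}\,d\kappa_i(0)\,S_i=\Lambda^{\tau_i}+\CO(h^c),
\end{equation*}
for some tame symplectic matrices $S_i$, uniformly with respect to the word.
\end{lemma}

\begin{proof}
We use two classical theorems. By the theorem of Oseledets, for almost every $\rho$ there is a symplectic map $S(\rho)$ from $\R^{2d}$ onto the transversal space at $\rho$ such that
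\begin{equation} \label{b2}
S_\tau(\rho)=d\varphi_\tau(\rho)S(\rho)\Lambda^{-\tau}\quad\text{satisfies}\quad\ln\|S_\tau(\rho)\|=o(|\tau|)\quad\text{as }|\tau|\to\infty .
\end{equation}
Let $B_\tau(\rho,r_0)$ be the set of points whose orbit stays $r_0$-close to that of $\rho$ during $[0,\tau]$. By the theorem of Brin and Katok \cite{BK}, for $\delta'>0$ and $r_0$ small enough,
\begin{equation} \label{b3}
e^{-(H+\delta')\tau}\leq\mu\big(B_\tau(\rho,r_0)\big)\leq\mu\big(B_\tau(\rho,\sqrt{r_0})\big)\leq e^{-(H-\delta')\tau}
\end{equation}
for all large $\tau$, uniformly for $\rho$ in a set $K'$ of measure at least $1-\delta'$. The construction depends on whether or not
\begin{equation} \label{b4}
\ln\dist(\varphi_\tau(\rho),\rho)=o(|\tau|)\quad\text{as }|\tau|\to\infty,\quad\text{for almost every }\rho .
\end{equation}

We first check that $H>0$ implies \eqref{b4}, by an argument in the spirit of \cite{OW}. Fix $c_1>0$. Let $X_j$ be the set of $\rho\in K'$ such that $\dist(\varphi_\tau(\rho),\rho)\leq e^{-c_1j}$ for some $\tau\in[j-1,j]$. By \eqref{b3}, $K'$ is covered by $e^{(H+\delta')j}$ sets $B_j(\cdot,2r_0)$. Take two points of $X_j$ in one of these sets, whose times $\tau$ agree up to $r_0$. After time $\tau$, each orbit repeats its own beginning. Hence they stay $\CO(r_0)$-close up to time $(1+c_2)j$, where $c_2>0$ depends only on $c_1$ and the flow. This gives
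\begin{equation*}
\mu(X_j)\leq Ce^{(H+\delta')j-(H-\delta')(1+c_2)j},
\end{equation*}
which is summable for $\delta'$ small. Negative times are treated in the same way, and \eqref{b4} follows from the Borel--Cantelli lemma.

\underline{Case (I):} \eqref{b4} holds. Take a compact set $K''$ of positive measure, close to the center of a chart, on which \eqref{b2}, \eqref{b3} and \eqref{b4} are uniform. We take $\delta'=\delta H/3$ if $H>0$. After a change of constants, the same estimates hold on the projection $\Sigma''$ of $K''$ to $\Sigma$ along the flow. Let $m=\lceil T_0L/\ell\rceil+1$, which is independent of $h$. By the ergodic theorem, with probability tending to $1$, the orbit of $\rho$ meets $\Sigma''$ at some time $t_j(\rho)\in[j\ell,(j+1/2)\ell]$ for each $0\leq j\leq m$. By the pigeonhole principle, there is a set $X$ of measure at least $\sigma^{Cm}$ on which all the times $t_j(\rho)$ and all the points $\varphi_{t_j(\rho)}(\rho)$ are constant up to $\sigma$. Here $C$ depends only on $d$.

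One element of $X$ defines the points $\rho_j$ and the times $\ell_j=t_j-t_{j-1}$. Let $\CA_j$ be a maximal $r_0$-separated family among the $j$-th segments of the orbits issued from $X$. If $H=0$, we keep one segment only. By invariance of $\mu$ and \eqref{b3}, we have $\#\CA_j\geq c\sigma^{Cm}e^{(H-\delta')\ell_j}$ when $H>0$. This gives $ii)$ if $a'$ is small enough. We take $a=a'/2$. By \eqref{b4}, the other intersections with $\Sigma$ of the orbit of a point of $\Sigma''$, during a time $\CO(L)$, are at distance at least $h^{o(1)}\gg r$ from that point. This gives $i)$ and $iii)$, for all small $h$.

\underline{Case (II):} \eqref{b4} fails, so that $H=0$. Take a point $\rho_*$ which satisfies \eqref{b2} but not \eqref{b4}, say for $\tau\to+\infty$, the other case being symmetric. Center the chart at $\rho_*$. If $\rho_*$ is periodic, its primitive orbit is the only letter, and any small $h$ is allowed. Otherwise, call \emph{return} a time $\tau>0$ with $\varphi_\tau(\rho_*)\in\Sigma$, and call $l=-\ln|\varphi_\tau(\rho_*)-\rho_*|$ its \emph{depth}. For some $c_1>0$, there are arbitrarily large returns with $l\geq c_1\tau$. Fix a large integer $q$. A return is \emph{isolated} if $l\geq c_1\tau/2$ and all the earlier returns have depth at most $(1-\frac1{2q})l$. We claim that there are isolated returns of arbitrarily large depth.

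Start from a return with $l\geq c_1\tau$ and $l$ large, and suppose that no isolated return has depth at least $l/2$. Applying the definition $q$ times gives $q+1$ distinct returns in $]0,\tau]$, of depth at least $(1-\frac1{2q})^ql\geq l/2$. Two of them differ by at most $\tau/q$. Their difference is close to a return $\tau'\leq2\tau/q$, whose depth satisfies
\begin{equation*}
l'\geq l/2-C\tau/q-C\geq l/3 .
\end{equation*}
For $q$ large, we thus have $l'\geq c_1\tau'$ and $l'^2/\tau'\geq l^2/\tau$. We repeat the argument with $\tau'$. Returns are bounded from below, so all the successive depths are at least $c\sqrt l$. The times decrease geometrically, so the process stops. This proves the claim.

Given an isolated return, define $h$ by $h^{a'}=e^{-l}$, and set $a=(1-\frac1{2q})a'$. These values of $h$ form $\SH$. If $a'$ is small, then $\tau\leq2a'L/c_1\leq\ell$. We take $\rho_j=\rho_*$, $\ell_j=\tau$, $m=\lceil T_0L/\tau\rceil$, and the loop $\varphi_{[0,\tau]}(\rho_*)$ as the only letter. Then $i)$, $ii)$ and $iii)$ hold.

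It remains to prove $iv)$. Up to $\CO(\sigma^{1/2})$, a word is the concatenation of a bounded number of true orbit segments of length $\CO(L)$, along which the frames \eqref{b2} are tame. This is clear in Case (I), and in Case (II) if $\tau\geq cL$. If $\tau<cL$, we group the loops in packets of duration between $cL$ and $2cL$, the last one being possibly shorter. For $c$ small, the true orbit of $\rho_*$ follows such a packet up to $\CO(\sigma^{1/2})$.

Along each segment, we use the frames \eqref{b2}. At a junction between two segments, let $S$ and $S'$ be the incoming and outgoing frames, and let $G=S'^{-1}S$. For $|\tau|\leq cL$ with $c$ small, the differentials of the flow along the two orbits agree up to a factor $1+o(1)$. By \eqref{b2}, $\Lambda^\tau G\Lambda^{-\tau}$ is then tame for $\tau=\pm cL$. Hence $G=G_0+\CO(h^{c'})$, where $c'>0$ and $G_0$ is tame and commutes with $\Lambda$. We make $G_0$ symplectic by replacing it with $G_0(G_0^\dagger G_0)^{-1/2}$, where $\dagger$ is the symplectic adjoint. We then multiply the outgoing frames on the right by $G_0$. This is done a bounded number of times, so the frames remain tame.
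\end{proof}

Fix $c_0>0$ smaller than $a$, $a'-a$ and the exponent in Lemma \ref{l1} $iv)$. We use the radii
\begin{equation*}
r_i=rh^{ic_0/10},\qquad r\gg r_1\gg r_2\gg r_3\gg r_4\gg\sigma\gg h^{\beta/4}.
\end{equation*}
For a letter $b$ and $r_4\leq\varrho\leq r_1$, let $X_b(\varrho)\subset\Sigma$ be the set of points which, together with their images under the successive steps of $b$, lie within $\varrho$ of the centers of the charts. Let $X_b'(\varrho)\subset\Sigma$ be its final image. By the choice of $\ell$, the $h^{2\beta/3}$-neighborhood of $X_b(\varrho)$ is contained in $X_b(2\varrho)$. By Lemma \ref{l1} $ii)$ and $iii)$, these neighborhoods are disjoint for distinct letters. The same holds for the sets $X_b'$. Thus there are real symbols, bounded in $S_\beta(\R^{2d})$, as follows:
\begin{itemize}
\item $W$ is supported in $\bigcup_jB(\rho_j,r/2)$, vanishes on each $X_b(4r_2)$, and equals $1$ on $\bigcup_jB(\rho_j,r/4)\setminus\bigcup_bX_b(8r_2)$;
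\item $\chi_b$ equals $1$ on $X_b(32r_2)$ and is supported in $X_b(64r_2)$, and $\chi_b'$ is defined in the same way with $X_b'$.
\end{itemize}

Let $\CT(\omega)=e^{-i\Op(l_\omega)/h}$ be the phase space translation by $\omega\in\R^{2d}$, where $l_\omega$ is the corresponding linear form. Set $s=h^{(k+1)\beta}$. If $H>0$, we attach to each letter a phase $\vartheta_b$, uniform in $[0,2\pi]$, and two centered Gaussian vectors $\omega_b,\omega_b'\in\R^{2d}$ with covariance $2s^2I$. All these variables are independent. If $H=0$, we set them equal to $0$. The number of words is polynomial in $h^{-1}$, and with probability $1-\CO(h^\infty)$ we have
\begin{equation} \label{b5}
|\omega_b|,|\omega_b'|\leq sL\qquad\text{for all letters }b .
\end{equation}

Suppose that the chart of $\Sigma$ contains $\{|t|\leq5t_0\}$, and take $\theta\in C_0^\infty(]0,t_0[)$ non-negative with integral $1$. With $F$ the operator of this chart, we define
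\begin{equation} \label{b6}
\begin{aligned}
A&=hL^2F\,\theta(t-t_0)\Op(W)^2F^*,\\
Q&=F\sum_b\Big(\theta(t-2t_0)\Op\big(\chi_b(l_{\omega_b}+h\vartheta_b)\big)+\theta(t+2t_0)\Op(\chi_b'l_{\omega_b'})\Big)F^*,
\end{aligned}
\end{equation}
and $P_\alpha=P+Q+\alpha A$. Both operators are self-adjoint, and $A\geq0$. Since $K$ lies over $\{\chi>0\}$, we can take $F=\chi\widetilde F$ with $\widetilde F$ compactly microlocalized. For bounded real $\alpha$ and under \eqref{b5}, it follows that $P_\alpha=P(v+w)$, where $w$ is a real Schwartz function. Its seminorms with at most $k$ derivatives are $\CO((sL+hL^2)h^{-k\beta})=o(1)$.

\section{Proof of the creation of resonances} \label{s3}

Let $\Psi_i=\Op(\psi(\zeta/r_i))$ in the current chart, where $\psi\in C_0^\infty(B(0,1);[0,1])$ equals $1$ on $B(0,1/2)$. For a letter $b$ and $|e|\leq h^\beta$, let $M_b(e)$ be the product of $\CT(\omega_b)$, of the operators $M(e)$ of the steps of $b$, and of $\CT(\omega_b')$, applied in this order. A cut-off $\Psi_1$ is placed before each factor. For a word $\bb=(b_1,\ldots,b_m)$, we set $M_\bb=M_{b_m}\cdots M_{b_1}$. We also define
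\begin{equation*}
\rk(\tau)=\prod_{j=1}^d\max\big(1,h^{-1}e^{-\lambda_j\tau}\big).
\end{equation*}
By \eqref{a2}, we have for all $\tau\geq0$
\begin{equation} \label{c1}
e^{(1-\delta)H\tau}\rk(\tau)\geq h^{-(1-\delta)D}.
\end{equation}
The first lemma describes a single word, for times which may be far beyond the Ehrenfest time.

\begin{lemma}\sl \label{l2}
Assume \eqref{b5} and $|e|\leq h^\beta$. Let $M$ be a product of consecutive factors of $M_\bb(e)$, with total duration $\tau\geq0$. Let $j\in\{2,3\}$ and $U=\Psi_jM\Psi_j$.

$i)$ Modulo $\CO(h^\infty)$, $U$ is unchanged if one inserts between its factors operators whose symbols are bounded in $S_{3\beta}$ and equal to $1$ on $B(0,r_{j-1}/2)$. This remains true in the presence of $\CO(L)$ other factors with symbols bounded in $S_{3\beta}$.

$ii)$ We have
\begin{equation*}
cr_4^{2d}h^{-d}e^{-\lambda\tau}\leq\|U\|_2^2\leq Ch^{-d}e^{-\lambda\tau}\qquad\text{and}\qquad\|U\|_4^4\leq Ch^{-2d}e^{-2\lambda\tau}\rk(\tau)^{-1}.
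\end{equation*}
\end{lemma}

\begin{proof}
We regard the translations as steps of duration $0$, so that there are $J=\CO(L)$ steps. Let $\widehat\Lambda^\tau$ be the unitary dilation which quantizes $\Lambda^\tau$. We first reduce each step to such a dilation, by a finite time version of the non-stationary normal forms of \cite{GK}.

Up to a phase, a step is microlocally the product of three operators: a translation of size $\CO(\sigma)$, the metaplectic operator of its differential, and the propagator of a real time-dependent symbol $\CO(|\zeta|^3)+\CO(h)$. We conjugate by the metaplectic operators of the $S_i$ and rescale $\zeta$ by the factor $r$. The new Planck constant is $\hbar=h/r^2$. By Lemma \ref{l1} $iv)$, the $i$-th step becomes $\widehat\Lambda^{\tau_i}N_i$. Up to a phase, $N_i$ is the propagator of a real symbol $f+\hbar f'$, where $f,f'=\CO(h^{c_0})$ in $C^\infty$ on any fixed ball. The derivatives of order $q\geq2$ of its canonical map $\widetilde\kappa_i$ are $\CO(h^{c_0(q-1)})$. Up to $\CO(h^2)$ in $C^\infty$, we may therefore replace the generating function of $\widetilde\kappa_i$ by a Taylor polynomial of fixed degree. Then $\widetilde\kappa_i$ is holomorphic, and equal to $\mathrm{id}+\CO(h^{c_0})$, on any fixed complex ball.

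Suppose more generally that $\widetilde\kappa_i=\mathrm{id}+\CO(\epsilon)$ on any fixed complex ball, with $\epsilon\leq h^{c_0}$. Then $\widetilde\kappa_i=\mathrm{id}+H_{f_i}+\CO(\epsilon^2)$, where $f_i=\CO(\epsilon)$ is holomorphic and real on the real domain. We solve
\begin{equation*}
g_{i+1}\circ\Lambda^{\tau_i}-g_i=f_i,\qquad0\leq i<J,
\end{equation*}
one monomial at a time. If composition with $\Lambda$ multiplies the monomial by a number at least $1$, we solve forwards from $g_0=0$. Otherwise we solve backwards from $g_J=0$. No divisor appears, and Cauchy's estimates give $g_i=\CO(J\epsilon)$ on any fixed ball. Therefore
\begin{equation*}
\exp(-H_{g_{i+1}})\circ\Lambda^{\tau_i}\widetilde\kappa_i\circ\exp(H_{g_i})=\Lambda^{\tau_i}\big(\mathrm{id}+\CO(J^2\epsilon^2)\big).
\end{equation*}
After a bounded number of iterations, the error is $\CO(h^2)$. We cut off the $g_i$ outside a large ball and conjugate by their propagators. The new operator $N_i$ has amplitude $1+\CO(h^{c_0/2})$ up to a phase, and its canonical map is $\mathrm{id}+\CO(h^2)$. It is thus pseudodifferential.

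Back in the original scale, we have obtained unitary operators $Y_i$ which transform the $i$-th step, microlocally in $B(0,r)$ and up to a phase, into
\begin{equation} \label{c2}
\widehat\Lambda^{\tau_i}\Op(1+a_i),\qquad a_i(r\,\cdot)=\CO(h^{c_0/2})\text{ in }C_0^\infty\text{ of a fixed ball}.
\end{equation}
The canonical map of $Y_i$ is $S_i\circ(\mathrm{id}+\CO(rh^{c_0/2}))$. It changes the radii $r_1,\ldots,r_4$ by tame factors only, and conjugation by $Y_i$ sends $S_{3\beta}$ into $S_{4\beta}$.

We now prove $i)$ in this model. Let $\varrho=(r_jr_{j-1})^{1/2}$. The right factor $\Psi_j$ localizes to $|\eta|\leq\varrho$. The dilations do not increase $|\eta|$, and a pseudodifferential factor changes $\eta$ by at most $\varrho/L^2$, modulo $\CO(h^\infty)$. Hence a cut-off to $|\eta|\leq2\varrho$ can be inserted at any place in the product. Starting from the left and taking adjoints, the same is true for a cut-off to $|y|\leq2\varrho$. Between these two cut-offs, an operator as in $i)$ equals the identity modulo $\CO(h^\infty)$. All the partial products have norm at most $C^J=\CO(h^{-C})$, and $i)$ follows.

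In particular, the factors $\Psi_1$ can be removed in the model. By Fourier inversion, $\Op(a_i)$ is a superposition of translations with total mass $\CO(h^{c_0/2})$. Moving all the translations to the left, we get, up to a phase,
\begin{equation} \label{c3}
U\equiv\Psi_jY_J\Big(\int\CT(\omega)\widehat\Lambda^\tau\,d\pi(\omega)\Big)Y_0^*\Psi_j,
\end{equation}
where the measure $\pi$ is the Dirac mass at $0$ up to $o(1)$ in total variation. For $u_1,u_2\in L^2(\R^d)$ and every $\omega$, a direct computation gives
\begin{equation} \label{c4}
\big\|u_1(y)\CT(\omega)\widehat\Lambda^\tau u_2(hD_y)\big\|_2^2=(2\pi h)^{-d}e^{-\lambda\tau}\|u_1\|_{L^2}^2\|u_2\|_{L^2}^2 .
\end{equation}
We can insert these two multipliers in \eqref{c3}, with $u_1=u_2$ the indicator function of $[-1,1]^d$. This gives the upper bound on $\|U\|_2$. With this choice, the operator in \eqref{c4} is a tensor product of one-dimensional contractions. Bounding each of them by $1$ or by its Hilbert--Schmidt norm, we find
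\begin{equation*}
\|U\|^2\leq C\prod_{j=1}^d\min\big(1,h^{-1}e^{-\lambda_j\tau}\big)=Ch^{-d}e^{-\lambda\tau}\rk(\tau)^{-1}.
\end{equation*}
The bound on $\|U\|_4^4\leq\|U\|^2\|U\|_2^2$ follows. For the lower bound, let $u_1=u_2$ be a smooth cut-off at scale $r_4$, and consider $u_1(y)Y_J^*UY_0u_2(hD_y)$. The argument used for $i)$ removes the two factors $\Psi_j$. We conclude with \eqref{c3} and \eqref{c4}, whose right-hand side does not depend on $\omega$.
\end{proof}

We now add up all the words. Set
\begin{equation*}
B(e)=\sum_\bb e^{-i(\vartheta_{b_1}+\cdots+\vartheta_{b_m})}\Psi_3M_\bb(e)\Psi_3,\qquad Z=h^{-d}e^{-\lambda T}\prod_{j=1}^m\#\CA_j .
\end{equation*}

\begin{lemma}\sl \label{l3}
Uniformly for $|e|\leq h^\beta$,
\begin{equation*}
\E\|B(e)\|_2^2\geq cr_4^{2d}Z\qquad\text{and}\qquad\E\|B(e)\|_4^4\leq Cs^{-8d}h^{(1-\delta)D}Z^2 .
\end{equation*}
\end{lemma}

\begin{proof}
If $H=0$, there is one word, and the result follows from Lemma \ref{l2} and \eqref{c1}. Assume $H>0$. Then $m$ is bounded, $D>0$, and $s^{-8d}h^{(1-\delta)D}\leq1$ for $\beta$ small. All the quantities below are polynomially bounded, so the failure of \eqref{b5} only contributes $\CO(h^\infty)$. The average over the phases removes the cross terms in $\|B\|_2^2$, and Lemma \ref{l2} gives the first estimate.

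Let $\CF$ exchange the two factors of $L^2(\R^d)\otimes L^2(\R^d)$. We expand
\begin{equation*}
\|B\|_4^4=\tr\big((B\otimes B)(B\otimes B)^*\CF\big)
\end{equation*}
and average over the phases. A term survives only if, at each position, the two letters in $(B\otimes B)^*$ are those in $B\otimes B$, in the same order (sign $+$) or in the opposite order (sign $-$). The terms are thus indexed by a pair of words $(\bb,\widetilde\bb)$, together with a sign at each position where $b_j\neq\widetilde b_j$. We add a sign $+$ before the first position and a sign $-$ after the last one. A \emph{wall} is the run of unsigned positions, possibly empty, between two consecutive opposite signs. There are $q\geq1$ walls.

Set $\Phi_j(X)=(M_{b_j}\otimes M_{\widetilde b_j})X(M_{b_j}\otimes M_{\widetilde b_j})^*$. A position with sign $-$ acts by $X\mapsto\Phi_j(X\CF)\CF$, and the others act by $\Phi_j$. At an unsigned position, $\Phi_j$ commutes with right multiplication by $\CF$. Hence the term is the trace of the operator obtained by applying $\Phi_1,\ldots,\Phi_m$ to the identity, with the cut-offs $\Psi_3$ at both ends, one right multiplication by $\CF$ in each wall, and none elsewhere.

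Consider an end of a wall which is not an end of the word. The adjacent position carries two distinct letters. Each of them has a translation on the side of the wall, and these two translations are independent of each other and of everything else. We call this place a \emph{cut}. By Lemma \ref{l2} $i)$, we can insert $\Psi_2$ on both sides of these translations. There are $q'\leq2q$ cuts and $q'+1$ pieces. Each cut separates a wall from a piece which is not a wall.

Let $\phi$ be the centered Gaussian density with covariance $s^2I$, and set $\Theta_\zeta=(2\pi h)^d\Op(\phi(\cdot-\zeta))$. Since $s^2\gg h$, Mehler's formula gives $0\leq\Theta_\zeta\leq C(h/s^2)^d$. The translations have law $\phi*\phi$. Computing Weyl symbols, we obtain for $X$ of trace class
\begin{equation*}
\E\big(\CT(\omega)X\CT(\omega)^*\big)=\int\tr(X\Theta_\zeta)\Theta_\zeta\frac{d\zeta}{(2\pi h)^d},\qquad\int\Theta_\zeta\frac{d\zeta}{(2\pi h)^d}=1 .
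\end{equation*}
We apply the first identity in both tensor factors at each cut. The term becomes the integral, over two variables $\zeta$ per cut, of a product of one kernel per piece. On a wall, the two words give the same operator $U$, and the kernel has the form
\begin{equation*}
\tr\big(\Theta_{\zeta_1}U\Theta_{\zeta_2}U^*\Theta_{\zeta_3}U\Theta_{\zeta_4}U^*\big).
\end{equation*}
On another piece, they give two operators $U,\widetilde U$, and the kernel is
\begin{equation*}
\tr\big(\Theta_{\zeta_1}U\Theta_{\zeta_2}U^*\big)\tr\big(\Theta_{\zeta_3}\widetilde U\Theta_{\zeta_4}\widetilde U^*\big)\geq0 .
\end{equation*}
At an end of the word, the operators $\Theta$ are replaced by the identity. We bound the kernel of a wall by $\|U\|_4^4$ times the norms of its operators $\Theta$. The other kernels then integrate to $\|U\|_2^2\|\widetilde U\|_2^2$. By Lemma \ref{l2}, the modulus of the term is at most
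\begin{equation*}
C(h/s^2)^{2dq'}h^{-2d(q'+1)}e^{-2\lambda T}\prod_{\rm walls}\rk(\tau)^{-1}\leq Ch^{-2d}e^{-2\lambda T}\prod_{\rm walls}s^{-8d}\rk(\tau)^{-1},
\end{equation*}
where $\tau$ is the duration of the wall.

The two words agree on the walls. For a given pattern of signs, Lemma \ref{l1} $ii)$ thus shows that there are at most $\prod_j(\#\CA_j)^2\prod_{\rm walls}e^{-(1-\delta)H\tau}$ pairs of words. By \eqref{c1}, the pattern contributes at most $CZ^2(s^{-8d}h^{(1-\delta)D})^q$. The number of patterns is bounded, and the lemma follows.
\end{proof}

We come back to the operators \eqref{b6}. Let
\begin{equation} \label{c5}
g(z)=e^{-iT(z-E_0)/h-L^2(z-E_0)^2}=\int e^{-i(T+\tau)(z-E_0)/h}\,d\mathcal N(\tau),
\end{equation}
where $\mathcal N$ is the centered Gaussian law with variance $2h^2L^2$. The integral defines $g$ of any bounded perturbation of $P$, and it depends holomorphically on the perturbation. We set
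\begin{equation*}
\fm=\big\lceil h^{-1-(1-\delta)D+\delta}\big\rceil,\qquad\gamma_1=\Gamma+\delta(H+1),
\end{equation*}
and we assume $T_0\geq3/\delta$.

\begin{lemma}\sl \label{l4}
For $h\in\SH$ small enough, there is a choice of the random variables, satisfying \eqref{b5}, for which $\chi g(P_{-i})\chi$ has at least $\fm$ singular values larger than $2e^{-\gamma_1T}$.
\end{lemma}

\begin{proof}
Take $0\neq u\in C_0^\infty(\R)$ supported in $|t|<\min(1,t_0/4)$, and set $f(e)=u(e/h^\beta)$. We claim that
\begin{equation} \label{c6}
\Psi_3F^*g(P_{-i})F\Psi_3f(hD_t)u(t)\equiv B(hD_t)e^{-L^2(hD_t)^2}f(hD_t)u(t)=:G .
\end{equation}
Here the cut-offs $\Psi_3$ on the right and on the left are centered at $\rho_0$ and $\rho_m$. The Gaussian average in \eqref{c5} only involves times $\CO(hL^2)$, modulo $\CO(h^\infty)$. The initial state does not meet the perturbation during these times, which gives the factor $e^{-L^2(hD_t)^2}$.

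Now follow, during the time $\ell_j$, a state microlocalized in $|t|\leq t_0/2$, $|e|\leq h^\beta$ and $\zeta\in B(\rho_{j-1},Cr_2)$. In the chart of $\Sigma$, the operator $P_{-i}-E_0$ is $hD_t$ plus operators in $y$ multiplied by functions of $t$ with disjoint supports. The evolution there is explicit. Crossing $]t_0,2t_0[$ applies $\CD=\exp(-L^2\Op(W)^2)$. This operator is a Gaussian average of the operators $e^{i\tau L\Op(W)}$, so it has a symbol in $S_{2\beta}$, given by a local expansion. Modulo $\CO(h^\infty)$, this symbol is $1$ in the interior of $\{W=0\}$ and $0$ in the interior of $\{W=1\}$. On our state, we thus have $\CD\equiv\sum_{b\in\CA_j}\CD_b$, where the symbol of $\CD_b$ is supported in $X_b(16r_2)$ and equals $1$ on $X_b(2r_2)$.

On the range of $\CD_b$, crossing $]2t_0,3t_0[$ applies $e^{-i\vartheta_b}\CT(\omega_b)$. By Egorov's theorem and Lemma \ref{l1} $i)$, the state then follows the letter $b$ without meeting the perturbation, and it evolves according to \eqref{b1}. At the end, it crosses $]-2t_0,-t_0[$ in the region where $\chi_b'=1$, which applies $\CT(\omega_b')$. The resulting state has the same form as before, near $\rho_j$. The total drift in $t$ along a word is $\CO(Lr_1)=o(1)$.

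This proves \eqref{c6} with $M_b\CD_b$ in place of $M_b$. By Lemma \ref{l2} $i)$, we may insert $\Psi_2$ between all the steps. By Egorov's theorem, each letter then acts only on $X_b(2r_2)$, where $\CD_b\equiv1$. We remove the operators $\CD_b$, and then the cut-offs $\Psi_2$. This gives \eqref{c6}.

For an operator-valued function $X$, we have $\|X(hD_t)u(t)\|_2^2=(2\pi h)^{-1}\|u\|_{L^2}^2\int\|X(e)\|_2^2\,de$. We apply this to $G$ and to $G^*G$. Lemma \ref{l3} yields
\begin{equation*}
\E\|G\|_2^2\geq ch^{\beta-1}r_4^{2d}Z,\qquad\E\|G\|_4^4\leq Ch^{-1}s^{-8d}h^{(1-\delta)D}Z^2,
\end{equation*}
and $Z\geq h^{-d}e^{-(2\Gamma+\delta H)T}$ by Lemma \ref{l1} $ii)$. Let $\fm'$ be the number of singular values of $G$ larger than $he^{-(\Gamma+\delta H)T}$. Modulo $\CO(h^\infty)$, the rank of $G$ is $\CO(h^{-n})$. Hence the smaller singular values account for less than half of $\E\|G\|_2^2$. For $\beta$ small, the Cauchy--Schwarz inequality gives
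\begin{equation*}
\E\,\fm'\geq\frac{(\E\|G\|_2^2)^2}{4\,\E\|G\|_4^4}\geq ch^{2\beta}r_4^{4d}s^{8d}h^{-1-(1-\delta)D}\geq2\fm .
\end{equation*}
Since $\fm'=\CO(h^{-n})$, some choice satisfies both \eqref{b5} and $\fm'\geq\fm$. We conclude with \eqref{c6}, $F=\chi\widetilde F$ and $e^{-\delta T}\leq h^3$.
\end{proof}

We fix this choice from now on. The next step is to recover a self-adjoint operator.

\begin{lemma}\sl \label{l5}
Let $u$ be subharmonic on $\mathbb C$, and non-positive on the upper or lower half of the closed unit disc. Let $\alpha_0$ be an interior point of this half disc, with $|\alpha_0|\leq\delta^2$ and $u(\alpha_0)\geq-u_0$, where $u_0>0$. Then $u\geq-(1+\delta)u_0$ on a subset of $[-1,1]$ of measure at least $\delta|\im\alpha_0|$.
\end{lemma}

\begin{proof}
Consider the harmonic measure of the half disc seen from $\alpha_0$. The diameter has mass $1-\CO(\delta^2)$, and the set where $u<-(1+\delta)u_0$ has mass at most $(1+\delta)^{-1}$. For $\delta$ small, the rest of the diameter has mass at least $\delta/2$. The density there is at most $(\pi|\im\alpha_0|)^{-1}$, by comparison with the half plane.
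\end{proof}

For a bounded perturbation $P'$ of $P$, let $u(P')$ be the mean of the logarithms of the $\fm$ largest singular values of $\frac12\chi g(P')\chi$. It equals $\fm^{-1}$ times the logarithm of the norm of the $\fm$-th exterior power. Thus it is subharmonic along holomorphic families. Since $A\geq0$, \eqref{c5} gives $\|g(P_\alpha)\|\leq2$ for $\im\alpha\leq0$ and $|\alpha|\leq\delta^{-2}$. We apply Lemmas \ref{l4} and \ref{l5} to $\alpha\mapsto u(P_{\alpha/\delta^2})$, with $\alpha_0=-i\delta^2$. This provides a self-adjoint operator $P'=P_\alpha$, with $\alpha\in[-\delta^{-2},\delta^{-2}]$, such that
\begin{equation} \label{c7}
u(P')\geq-(1+\delta)\gamma_1T .
\end{equation}

A last perturbation gives control of the resolvent. Let $\Pi$ be the spectral projector of $-h^2\Delta+x^2$ on $[0,h^{-3}]$, and let $(e_j)$ be the Hermite basis of its range. Let $\mathcal B$ be the set of the vectors $e_j$, $e_j+e_l$ and $e_j+ie_l$, with $j<l$. Define
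\begin{equation*}
V=h^{N_0}\sum_{\phi\in\mathcal B}x_\phi\langle\,\cdot\,,\phi\rangle\phi,\qquad\widetilde P=P'+\alpha\chi V\chi,
\end{equation*}
where $\alpha$ and the $x_\phi$ are now independent and uniform in $[-1,1]$. The cardinality of $\mathcal B$ is polynomial in $h^{-1}$, and so is each Schwartz seminorm of the Weyl symbols of these rank one operators. We fix $N_0$, depending only on $n$ and $\SU$, such that $\|V\|\leq h^2$ and $\widetilde P=P(v+w_h)$ with $w_h\in\SU$ for $h$ small. Let $R(z)$ be the continuation of $\chi(\widetilde P-z)^{-1}\chi$ to
\begin{equation*}
\Omega=\{|\re z-E_0|<\varepsilon,\ -\gamma h<\im z<2h\}.
\end{equation*}

\begin{lemma}\sl \label{l6}
There is $N_1$, depending only on $n$ and $N_0$, such that $\int_\Omega\|R(z)\|^{1/2}\,d^2z\leq h^{-N_1}$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
The truncated free resolvent $R_0(z)$ is $\CO(h^{-1})$ from $L^2$ to the semiclassical space $H^2$ for $z\in\Omega$, and so is its adjoint. Hence $(1-\Pi)R_0$ and $R_0(1-\Pi)$ are $\CO(h^2)$. The identities
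\begin{equation*}
R=R_0-R\Op(v+w_h)R_0=R_0-R_0\Op(v+w_h)R
\end{equation*}
then give $\|R\|\leq2\|\Pi R\Pi\|+1$.

Fix $z$, $\phi\in\mathcal B$, and all the variables except $x_\phi$. By the rank one perturbation formula, away from the poles, $\langle R(z)\phi,\phi\rangle$ is either $0$ or equal to $(\alpha h^{N_0}x_\phi+z')^{-1}$, with $z'\in\mathbb C$ independent of $x_\phi$. The mean in $x_\phi$ of the square root of its modulus is thus at most $C|\alpha|^{-1/2}h^{-N_0/2}$. This is integrable in $\alpha$. By polarization, these quantities control all the entries of $\Pi R\Pi$. We conclude with Fubini's theorem and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
For fixed $V$, the function $\alpha\mapsto u(P'+\alpha\chi V\chi)$ is subharmonic. It is non-positive on the unit disc, since $\|V\|\leq h^2$. By \eqref{c7} and the mean value inequality, it is at least $-(1+\delta)^2\gamma_1T$ at some point $\alpha_0$ with $|\alpha_0|=\delta^2$ and $|\im\alpha_0|\geq\delta^4$. Lemma \ref{l5} shows that $u(\widetilde P)\geq-(1+\delta)^3\gamma_1T$ with probability at least $\delta^5/2$. We choose $\widetilde P$ satisfying both this inequality and the bound of Lemma \ref{l6}. Since $\|g(\widetilde P)\|\leq1$,
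\begin{equation} \label{c8}
\chi g(\widetilde P)\chi\text{ has at least }\delta\fm\text{ singular values larger than }e^{-\gamma_2T},
\end{equation}
where $\gamma_2=(1+\delta)^3\gamma_1/(1-\delta)$. For $\delta$ small, we have $\gamma_2<\gamma$, and $\delta\fm\geq h^{-1-\nu}$ when $h$ is small.

Suppose that $\widetilde P$ has fewer than $\delta\fm\leq h^{-n}$ resonances in $\Omega$. Fix $\gamma_2<\gamma_3<\gamma_4<\gamma$. There are $\varepsilon'\in[\varepsilon/3,\varepsilon/2]$ and $\gamma'\in[\gamma_3,\gamma_4]$ such that the boundary of the rectangle $E_0+[-\varepsilon',\varepsilon']+i[-\gamma'h,h]$ is at distance at least $h^{n+2}$ from the resonances. The function $\|R\|^{1/2}$ is subharmonic away from the poles. By Lemma \ref{l6}, $\|R\|\leq h^{-N_2}$ on this boundary, with $N_2=2N_1+4n+8$.

We now expand the propagator in resonances, as in \cite{BZ}. The spectral theorem gives
\begin{equation*}
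g(\widetilde P)=\frac1{2i\pi}\Big(\int_{\R+ih}-\int_{\R-i\gamma'h}\Big)g(z)(\widetilde P-z)^{-1}dz,
\end{equation*}
with the $L^2$ resolvent on both lines. The second integral is $\CO(h^{-1}e^{-\gamma_3T})$. In the first one, the part $|\re z-E_0|\geq\varepsilon'$ is $\CO(h^\infty)$, by the Gaussian factor in $g$. We multiply by $\chi$ on both sides and push the remaining segment onto the three other sides of the rectangle. The vertical sides contribute $\CO(h^\infty)$. The sum of the residues has rank less than $\delta\fm$. Since $T\leq CL$, we see that $\chi g(\widetilde P)\chi$ is an operator of rank less than $\delta\fm$, plus $\CO(h^{-N_2}e^{-\gamma_3T})$.

The number $N_2$ does not depend on $T_0$. We may therefore take $T_0>N_2/(\gamma_3-\gamma_2)$, and this contradicts \eqref{c8} for $h\in\SH$ small.
\end{proof}

\section{Proof of the generic results} \label{s4}

The notations introduced in Sections \ref{s2} and \ref{s3} are no longer used.

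\begin{proof}[Proof of Theorem \ref{t1}]
For $s>0$, set $v_s(x,\xi)=sv(x,\xi/\sqrt s)$. The map $(s,v)\mapsto v_s$ is continuous with values in $\SX$. The operator $sP(v)$ with parameter $h$ is the operator $P(v_s)$ with parameter $h\sqrt s$. This scaling multiplies the resonances and the critical values of $p$ by $s$. By Sard's theorem, the open set $\SX_0$ of symbols for which $E_0$ is a regular value is dense.

For $\nu,\gamma$ rational and $j$ a large integer, consider the sets
\begin{align*}
\mathscr O&=\big\{v;\ N(P;1/j,\gamma)>h^{-1-\nu}\text{ for some }h<1/j\big\},\\
\mathscr O'&=\big\{v;\ N(P;h/j,\gamma)>h^{-\nu}\text{ for some }h<1/j\big\}.
\end{align*}
They are open, because for fixed $h$ the resonances are the discrete eigenvalues of a distorted operator which depends continuously on $v$. Their boundaries are thus closed and nowhere dense. Let $\SG$ be the complement in $\SX_0$ of all these boundaries. It is a dense $G_\delta$ set.

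Let $v\in\SG$ have an ergodic measure with $\nu<\nu'<D(\mu)$ and $\gamma>\gamma'>\Gamma(\mu)$. Theorem \ref{t4}, applied with $\nu'$, $\gamma'$ and $\varepsilon<1/j$, shows that $v\in\overline{\mathscr O}$. Moreover, among the resonances given by this theorem, at least $ch^{-\nu'}/j$ have their real part within $h/(2j)$ of some $E$ with $|E-E_0|\leq\varepsilon$. With $s=E_0/E$, the symbol $(v+w_h)_s$ then belongs to $\mathscr O'$ if $\varepsilon$ and $h$ are small. Since $\varepsilon$ and $\SU$ are arbitrary, $v\in\overline{\mathscr O'}$. By the definition of $\SG$, we get $v\in\mathscr O\cap\mathscr O'$ for all $j$. The theorem follows, as $\nu$ can be taken arbitrarily close to $D(\mu)$ and $\gamma$ arbitrarily close to $\Gamma(\mu)$.
\end{proof}

By Theorem \ref{t1} and \eqref{a3}, the upper limit in Theorem \ref{t3} lies between $\sup_\mu D(\mu)$ and $\nu_0$. The next lemma therefore completes the proof of that theorem. It is a two-sided version of the classical covering argument based on singular values \cite{Fa}. We use a volume estimate because the holonomies need not be Lipschitz.

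\begin{lemma}\sl \label{l7}
If $K$ is non-empty and hyperbolic, then $\nu_0\leq\sup_\mu D(\mu)$.
\end{lemma}

\begin{proof}
We may assume that $\sup_\mu D(\mu)<d$. Take $\sup_\mu D(\mu)<\nu<d$ and $q=\lfloor\nu\rfloor$. Let $\alpha_1\geq\cdots\geq\alpha_d$ be the singular values of $d\varphi_t(\rho)$ on the stable space. By symplectic duality, they are comparable to those of the inverse of $d\varphi_t(\rho)$ on the unstable space. The function $\phi_t=\alpha_1\cdots\alpha_q\alpha_{q+1}^{\nu-q}$ is submultiplicative along orbits. For ergodic $\mu$, the formula for $D(\mu)$ gives
\begin{equation*}
H(\mu)+\lim_{t\to\infty}\frac1t\int\ln\phi_t\,d\mu\leq-\lambda_1\big(\nu-D(\mu)\big)\leq-2c,
\end{equation*}
with $c>0$ independent of $\mu$. The bound $-2c$ extends to all invariant measures by ergodic decomposition. The entropy is upper semicontinuous on a hyperbolic set, and $t^{-1}\int\ln\phi_t\,d\mu$ decreases along $t=2^j$. By compactness and the variational principle, there is $t_0$ such that $f=t_0^{-1}\ln\phi_{t_0}$ has topological pressure less than $-c$. Thus, for any subset $X\subset K$ whose orbits are $r_0$-separated on $[0,\tau]$,
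\begin{equation} \label{d1}
\sum_{\rho\in X}\exp\int_0^\tau f(\varphi_{t'}(\rho))\,dt'\leq C_{r_0}e^{-c\tau}.
\end{equation}
Submultiplicativity also gives $\ln\phi_t\leq\int_0^tf\circ\varphi_{t'}\,dt'+C$. We fix $t$ large, and then $r_0$ small. Below, $C$ is independent of $t$ and $r_0$.

Let $\varrho>0$ be small and $\rho\in K$. Let $\alpha^{(j)}<1$ be the value of $\alpha_{q+1}$ at $\rho_j=\varphi_{jt}(\rho)$, and set
\begin{equation*}
n_j=\phi_t(\rho_j)\big(\alpha^{(j)}\big)^{-\nu}=\prod_{i=1}^d\max\big(1,\alpha_i(\rho_j)/\alpha^{(j)}\big).
\end{equation*}
Define radii by $\varrho_0=\varrho$, $\varrho_{j+1}=\varrho_j/\alpha^{(j)}$ for $j\geq0$, and $\varrho_j=\varrho_{j+1}/\alpha^{(j)}$ for $j<0$. We stop at the first indices $j_-<0<j_+$ where they reach $1$, and set $J=j_+-j_-$. We claim that the points of $K$ whose orbit stays $r_0$-close to that of $\rho$ during $[j_-t,j_+t]$ are covered by
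\begin{equation} \label{d2}
C^J\varrho^{-1}\prod_{j_-\leq j<j_+}n_j
\end{equation}
balls of radius $C\varrho$.

Take a section through each $\rho_j$, with coordinates $\zeta_j=(y_j,\eta_j)$ along the unstable and stable spaces. The orbits in question solve
\begin{equation*}
y_j-A_jy_{j+1}-f_j(\zeta_j)=0,\qquad\eta_{j+1}-B_j\eta_j-g_j(\zeta_j)=0,\qquad j_-\leq j<j_+ .
\end{equation*}
The singular values of $A_j$ and $B_j$ are comparable to the $\alpha_i(\rho_j)$. For $r_0$ small, $f_j$ and $g_j$ extend smoothly to $\R^{2d}$ with Lipschitz constants at most $\alpha^{(j)}/10$. Let $\Phi$ send a sequence $(\zeta_j)$ to the left-hand sides of these equations, together with $y_{j_+}$ and $\eta_{j_-}$. For the supremum norm, $\Phi$ is the identity plus a $1/2$-Lipschitz map. It is thus injective, with Jacobian at least $C^{-J}$.

Around each solution, consider the box where $y_j$ and $\eta_j$ vary by at most $\varrho_j$. Its image under $\Phi$ lies in the product of $B(0,2\varrho_{j_+})\times B(0,2\varrho_{j_-})$ with the sets
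\begin{equation*}
\big(B(0,2\varrho_j)+A_jB(0,\varrho_{j+1})\big)\times\big(B(0,2\varrho_{j+1})+B_jB(0,\varrho_j)\big),\qquad j_-\leq j<j_+ .
\end{equation*}
The $j$-th set has volume at most $Cn_j\varrho_j^d\varrho_{j+1}^d$. Solutions whose points $\zeta_0$ are $4\varrho$-separated have disjoint boxes. Comparing volumes, there are at most $C^J\prod_jn_j$ of them. The direction of the flow adds a factor $\varrho^{-1}$, and this proves \eqref{d2}.

For each pair $(j_-,j_+)$, take a maximal family of points of $K$ with these indices whose orbits are $r_0$-separated on $[j_-t,j_+t]$. We have $\prod_j\alpha^{(j)}\geq c_t\varrho^2$. By \eqref{d1} and \eqref{d2}, the number of balls of radius $C\varrho$ needed to cover $K$ is at most
\begin{equation*}
C_{t,r_0}\,\varrho^{-1-2\nu}\sum_{j_-,j_+}C^Je^{-ctJ}.
\end{equation*}
The sum converges for $t$ large. Hence $\nu_0\leq\nu$, and the lemma follows.
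\end{proof}

\end{document}
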